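\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\dist}{\operatorname{dist}}

\title{Harmonic gradients without bounded rays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Makarov, a Bloch harmonic gradient in the half-plane is
bounded along many vertical rays. We show that in higher dimensions there
may be no such ray, and that the gradient may even tend to infinity at
every boundary point. If the Hessian is at most $\omega(y)/y$ at height
$y$, a bounded ray is guaranteed if and only if
$\int_0^1\omega(y)^3\,dy/y<\infty$.
\end{abstract}

\section{Introduction}

An analytic Bloch function in the half-plane may have no finite vertical
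limit, but it always stays bounded along some vertical rays. Our aim is
to find out how much of this survives for gradients of harmonic functions
in higher dimensions.

Points of $\R^{d+1}_+$ are written $(x,y)$, with $x\in\R^d$ and $y>0$. A
\emph{gauge} is a bounded nondecreasing function
$\omega:(0,\infty)\to(0,\infty)$ such that $\omega(y)/y$ is
nonincreasing. Gauges are continuous. A harmonic function $F$ in
$\R^{d+1}_+$ has an \emph{$\omega$-Bloch gradient} if the operator norm
of its Hessian satisfies
\[
y\,\|HF(x,y)\|\le\omega(y),\qquad (x,y)\in\R^{d+1}_+ .
\]
The gradient is \emph{Bloch} if this holds for a constant gauge, and
\emph{little Bloch} if it holds for a gauge with $\omega(0+)=0$. Suppose
that $F$ is the Poisson extension of a bounded continuous function $f$.
Then $\nabla F$ is Bloch if and only if $f$ is in the Zygmund class, that
is, $f(x+h)+f(x-h)-2f(x)=O(|h|)$ uniformly in $x$. Likewise, little Bloch
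gradients correspond to the small Zygmund class, defined with $o(|h|)$.
See \cite[Chapter V]{St} and \cite[Proposition 2.2]{DLN2}. Following
\cite{DLN2}, put
\begin{align*}
\D(\nabla F)&=\{x\in\R^d:\limsup_{y\to0}|\nabla F(x,y)|<\infty\},\\
\D_0(\nabla F)&=\{x\in\R^d:\nabla F(x,y)\text{ has a finite limit as }y\to0\}.
\end{align*}

For $d=1$, Makarov proved that $\D(\nabla F)$ has Hausdorff dimension $1$
in every interval if $\nabla F$ is Bloch, and that so does
$\D_0(\nabla F)$ if $\nabla F$ is little Bloch (\cite{M}, see also
\cite[Theorem C]{DLN2}). For $d\ge2$, each single partial derivative is
still bounded on a set of rays of dimension $d$ (\cite{L}). Donaire,
Llorente and Nicolau showed that the tangential gradient $\nabla_xF$ is
bounded on a set of rays of dimension at least $1$, and that this cannot
be improved (\cite{DLN1}). In \cite[Section 3]{DLN2} they ask how large
the set $\D(\nabla F)$ of the full gradient has to be, and they prove
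that it has dimension $d$ when $\nabla F$ satisfies a weak
quasiregularity condition. Without such a condition it has not been
known, as far as we are aware, whether $\D(\nabla F)$ contains even one
point. Our main result settles this for every gauge.

\begin{theorem}\label{th1}
Let $d\ge2$ and let $\omega$ be a gauge.
\begin{description}
\item[(a)] If $\int_0^1\omega(y)^3\,dy/y<\infty$, then $\D_0(\nabla F)$
is dense in $\R^d$ for every harmonic function $F$ with an
$\omega$-Bloch gradient.
\item[(b)] If $\int_0^1\omega(y)^3\,dy/y=\infty$, there is a bounded
harmonic function $F$ with an $\omega$-Bloch gradient for which
$\D(\nabla F)$ is empty.
\end{description}
\end{theorem}

The classical condition in this subject is quadratic: if
$\int_0^1\omega(y)^2\,dy/y<\infty$, then $\nabla F$ converges along
almost every ray by the area theorem (\cite[Chapter VII]{St}). For
$\omega(y)=(\log(e/y))^{-\beta}$, $y\le1$, that condition is
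$\beta>1/2$, while the critical exponent in Theorem \ref{th1} is $1/3$.
We do not determine the least possible dimension of $\D_0(\nabla F)$
between the two thresholds.

Theorem \ref{th1} is proved in Section 2. Part (a) adapts the stopping
time argument that Nicolau and Seco used for smooth sets (\cite{NS}).
They force a density to converge by letting it move away from a target
and then bringing it back. The excursions shrink to zero but remain much
larger than the modulus of smoothness. We treat the normal derivative in
the same way. Their two families of cubes, where the density goes up or
down, are replaced by the points where the boundary function is touched
by a paraboloid from below or from above. The use of extremal points to
find points of differentiability is classical (\cite{Z}). The new issue
is that each change of side disturbs the tangential gradient. We show
that it need only add $O(\omega^2)$ to its squared length. An excursion
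of size $\varepsilon$ lasts at least about $\varepsilon/\omega$ dyadic
scales, and this explains the cube.

Part (b) shows that the loss cannot be avoided. We add waves whose slopes
are orthogonal to the current gradient, a device which goes back to Nash
(\cite{N}) and is also behind the example in \cite{DLN1}. The points
which escape the resulting growth lie near the creases of the waves, and
there the normal derivative varies a lot.

It is natural to ask next whether the upper limit can be replaced by a
limit. For $d=1$, Privalov's uniqueness theorem prevents $|\nabla F|$
from tending nontangentially to infinity on a set of positive measure.
Wolff showed that several uniqueness theorems of this kind fail for
gradients in space (\cite{W}). In Section 3 we prove that infinite limits
can occur at every point, and that the little Bloch condition rules this
out.

\begin{theorem}\label{th2}
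Let $d\ge2$.
\begin{description}
\item[(a)] There is a function in the Zygmund class of $\R^d$ whose
Poisson extension $F$ satisfies $\lim_{y\to0}|\nabla F(x,y)|=\infty$ for
every $x\in\R^d$.
\item[(b)] If $F$ is harmonic and $\nabla F$ is little Bloch, then
$\liminf_{y\to0}|\nabla F(x,y)|<\infty$ for a dense set of points $x$.
\end{description}
\end{theorem}

A Bloch gradient has bounded oscillation on each horizontal section of a
cone, so the limits in (a) are nontangential. Theorem \ref{th1} with
$\beta=1/3$ shows that the little Bloch half of Makarov's theorem fails
as well.

\begin{corollary}
For every $d\ge2$ there is a function in the small Zygmund class of
$\R^d$ such that the gradient of its Poisson extension is unbounded along
every vertical ray.
\end{corollary}

\section{Proof of Theorem \ref{th1}}

\subsection{Preliminary results}

In this subsection $F$ is a harmonic function with an $\omega$-Bloch
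gradient. Throughout Section 2, the letter $C$ denotes constants which
depend at most on $d$. Integrating the Hessian gives, for $0<y\le s$,
\begin{equation}\label{eq:osc}
|\nabla F(x',y)-\nabla F(x,s)|\le\omega(s)\frac{|x'-x|}{s}
+\int_y^s\omega(t)\frac{dt}{t}.
\end{equation}
The first lemma is standard (compare \cite[Proposition 2.3]{DLN2}).

\begin{lemma}\label{lem1}
The function $F$ extends continuously to the closed half-space. If
$f=F(\cdot,0)$, $|h|\le s$ and $0\le y\le s$, then
\[
|F(x+h,y)-f(x)-\nabla F(x,s)\cdot(h,y)|\le4s\,\omega(s).
\]
\end{lemma}

\begin{proof}
Taylor's formula reads
\[
F(x',y)=F(x',s)+(y-s)\partial_yF(x',s)+\int_y^s(t-y)\,\partial_y^2F(x',t)\,dt .
\]
The integrand is bounded by $\omega(s)$, which gives the continuous
extension. Let $L$ be the first order Taylor polynomial of $F$ at
$(x,s)$. Since $\|HF\|\le\omega(s)/s$ at height $s$, the formula gives
$|F-L|\le\frac52s\,\omega(s)$ at $(x+h,y)$ and $|F-L|\le s\,\omega(s)$ at
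$(x,0)$. Subtracting finishes the proof.
\end{proof}

We call $x$ a \emph{contact point} with \emph{sign} $\sigma\in\{1,-1\}$,
\emph{slope} $p\in\R^d$, \emph{radius} $r$ and \emph{opening} $\kappa$ if
\[
\sigma\,\bigl(f(x+h)-f(x)-p\cdot h\bigr)\le\kappa|h|^2/r,\qquad|h|\le r .
\]
It is then also a contact point with any radius $s\le r$ and any opening
at least $\kappa s/r$. Above a contact point the tangential gradient is
nearly constant and the normal derivative is nearly monotone.

\begin{lemma}\label{lem2}
Let $x$ be a contact point as above and put $\theta=\omega(r)+\kappa$.
Let $0<y\le r$ and $|h|\le r$. Then:
\begin{description}
\item[(a)] $|\nabla_xF(x,y)-p|\le4\theta$ and
$|f(x+h)-f(x)-p\cdot h|\le8\theta|h|$.
\item[(b)] $\sigma\,(\partial_yF(x,y)-\partial_yF(x,r))\le C\theta$.
\item[(c)] If $\omega(0+)=0$ and $x\notin\D_0(\nabla F)$, then
$\sigma\,\partial_yF(x,y)\to-\infty$ as $y\to0$.
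\end{description}
\end{lemma}

\begin{proof}
For every $h$ with $|h|=y$, Lemma \ref{lem1} and the contact inequality
give $\sigma(\nabla_xF(x,y)-p)\cdot h\le4\theta y$. This is the first
estimate in (a). The second follows from it and Lemma \ref{lem1} with
$s=|h|$.

For (b) we may take $\sigma=1$ and $x=0$. Consider the harmonic functions
\begin{align*}
u(h,y)&=F(h,y)-f(0)-p\cdot h-y\,\partial_yF(0,r),\\
b(h,y)&=8\theta\Bigl(\frac{|h|^2-dy^2}{r}+(d+1)y\Bigr)
\end{align*}
in the upper half-ball of radius $r$ centered at the origin. On the flat
part of its boundary, $u\le\theta|h|^2/r\le b$. On the spherical part,
Lemma \ref{lem1} and (a) give $u\le8\theta r$, while
$b=8\theta\,(r+(d+1)y(1-y/r))\ge8\theta r$. By the maximum principle,
$u(0,y)\le8(d+1)\theta y$. By Lemma \ref{lem1}, $u(0,y)/y$ differs from
$\partial_yF(0,y)-\partial_yF(0,r)$ by at most $4\theta$. This proves (b).

For (c), apply (a) and (b) with radius $s$ and opening $\kappa s/r$, and
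let $s\to0$. We obtain $\nabla_xF(x,y)\to p$, and we see that the upper
and lower limits of $\sigma\,\partial_yF(x,y)$ coincide and are less than
$+\infty$. Since $x\notin\D_0(\nabla F)$, they equal $-\infty$.
\end{proof}

The next lemma changes the sign of a contact point. What matters is that,
in one direction of our choice, the slope increases only by a quantity of
second order.

\begin{lemma}\label{lem3}
There is a constant $0<\eta_0\le1/200$, depending only on $d$, with the
following property. Let $\omega(s)\le\eta\le\eta_0$ and let $x$ be a
contact point with sign $\sigma$, slope $p$, radius $s$ and opening
$\eta^2$. Then for each unit vector $e\in\R^d$ there is a contact point
$x'$ with sign $-\sigma$, slope $p'$, radius $r=\eta^2s/40$ and opening
$\eta^2/4$, such that $|x'-x|\le s/2$ and:
\begin{description}
\item[(a)] $|p'-p|\le21\eta$ and $(p'-p)\cdot e\le124\eta^2$.
\item[(b)] $|\nabla_xF(x',y)-p'|\le\sqrt\eta$ for $0<y\le s$.
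\item[(c)] The function
$m(y)=-\sigma\,(\partial_yF(x',y)-\partial_yF(x,s))$ satisfies
$|m(y)|\le\sqrt\eta/2$ for $r\le y\le s$, and $m(y)\le\sqrt\eta$ for
$0<y\le r$.
\end{description}
\end{lemma}

\begin{proof}
Changing the signs of $F$, $p$ and $e$ if necessary, we may take
$\sigma=1$. Put $g(h)=(f(x+sh)-f(x))/s-p\cdot h$. By the contact
inequality and Lemma \ref{lem2},
\[
-9\eta|h|\le g(h)\le\eta^2|h|^2,\qquad|h|\le1 .
\]
Write $t=h\cdot e$, $\tau=\min\{t,1/4\}$ and $w=h-\tau e$, and define
\[
\phi(h)=20\eta\Bigl(\sqrt{\eta^2+|w|^2}-\eta\Bigr)-124\eta^2t .
\]
Then $\nabla\phi=20\eta\,w/\sqrt{\eta^2+|w|^2}-124\eta^2e$. The map
$h\mapsto w$ is $1$-Lipschitz and $w\cdot e\ge0$. Hence $\nabla\phi$ is
$20$-Lipschitz, $|\nabla\phi|\le21\eta$ and
$\nabla\phi\cdot e\ge-124\eta^2$.

Let $h_*$ be a point where $g+\phi$ attains its minimum over the
half-ball $K=\{|h|\le1,\ t\ge0\}$. On $K$ we have $t\le|h|\le\tau+|w|$.
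Using $124\eta\le1$, we get
\[
g+\phi\ge-10\eta|h|+20\eta|w|-20\eta^2\ge10\eta(|w|-\tau)-20\eta^2 .
\]
At $h=e/4$, however, $g+\phi\le\eta^2/16-31\eta^2\le-30\eta^2$. So
$\tau\ge|w|+\eta$ at $h_*$. It follows that $h_*\cdot e\ge\eta$ and
$|h_*|\le1/2$, so that $K$ contains the ball of radius $\eta$ centered at
$h_*$. Minimality now gives
\[
g(h_*+k)-g(h_*)+\nabla\phi(h_*)\cdot k\ge-10|k|^2,\qquad|k|\le\eta .
\]
Thus $x'=x+sh_*$ is a contact point with sign $-1$, slope
$p'=p-\nabla\phi(h_*)$ and the stated radius and opening, and (a) holds.

By \eqref{eq:osc}, for $r\le y\le s$,
\[
|\nabla F(x',y)-\nabla F(x,s)|\le\eta\,\bigl(1+\log(40/\eta^2)\bigr).
\]
For $y\le r$ we apply Lemma \ref{lem2} at $x'$, with $\theta\le2\eta$.
Together these give (b) and (c) with bounds $C\eta\log(1/\eta)$, which
suffices if $\eta_0$ is small.
\end{proof}

\subsection{The convergent case}

\begin{proof}[Proof of Theorem \ref{th1}, part (a)]
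Put $\Omega(s)=\int_0^s\omega(t)^3\,dt/t$. Since $\Omega$ is finite,
$\omega(0+)=0$. Suppose that an open ball $B\subset\R^d$ does not meet
$\D_0(\nabla F)$. Then Lemma \ref{lem2}(c) applies at every contact point
in $B$.

Let $c$ be the center of $B$. If $M$ is large, the maximum of
$f(x)-M|x-c|^2$ over $\overline B$ is attained at a point $x_0\in B$.
This is a contact point with sign $1$, some slope $p_0$, any small radius
$s$ and opening $Ms$. Take $\eta_0$ from Lemma \ref{lem3} and choose
$s_0$ so small that
\[
B(x_0,2s_0)\subset B,\quad Ms_0\le\eta_0^2,\quad\omega(s_0)\le\eta_0,
\quad\Omega(s_0)\le1/4 .
\]
We shall define points $x_j$, slopes $p_j$ and nonincreasing sequences
$s_j$ and $\eta_j$. The sizes of the excursions will be
\[
\varepsilon_j=\sqrt{\eta_j}+\sqrt{\Omega(s_j)}\le1,\qquad
\varepsilon_{-1}=\varepsilon_0 .
\]
With $\sigma_j=(-1)^j$, we require the following two conditions:
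\begin{description}
\item[(i)] $\omega(s_j)\le\eta_j$, and $x_j$ is a contact point with sign
$\sigma_j$, slope $p_j$, radius $s_j$ and opening $\eta_j^2$.
\item[(ii)] $\sigma_j\,\partial_yF(x_j,s_j)=-\varepsilon_{j-1}$.
\end{description}
Adding a multiple of $y$ to $F$ does not change $f$, $HF$ or
$\D_0(\nabla F)$. So we may assume that both conditions hold for $j=0$.

Assume that they hold for $j$. Apply Lemma \ref{lem3} with a unit vector
$e_j$, to be specified below. We obtain $x_{j+1}$, $p_{j+1}$ and a radius
$r\le s_j/2$. Note that $x_{j+1}\in B$, because
$|x_{j+1}-x_0|\le\sum_{i\le j}s_i/2\le s_0$. We have
$\sigma_{j+1}\partial_yF(x_j,s_j)=\varepsilon_{j-1}\ge\sqrt{\eta_j}$.
Hence, by Lemma \ref{lem3}(c), the function
$\sigma_{j+1}\partial_yF(x_{j+1},y)$ is positive on $[r,s_j]$ and at most
$2\varepsilon_{j-1}$ on $(0,s_j]$. By Lemma \ref{lem2}(c) it tends to
$-\infty$ as $y\to0$. Let $s_{j+1}$ be the largest $y<r$ at which it
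equals $-\varepsilon_j$, and put
\[
\eta_{j+1}=\max\{\omega(s_{j+1}),\eta_j/2\}\le\eta_j .
\]
Then (i) and (ii) hold for $j+1$. The choice of $s_{j+1}$ and Lemma
\ref{lem3}(b) give
\begin{equation}\label{eq:phase}
|\nabla F(x_{j+1},y)-(p_{j+1},0)|\le3\varepsilon_{j-1},\qquad
s_{j+1}\le y\le s_j .
\end{equation}

Next we estimate the total cost of the changes of sign. Between the
heights $s_j$ and $s_{j+1}$, the normal derivative above $x_{j+1}$
changes by at least $\varepsilon_j$. So \eqref{eq:osc} gives
\[
\varepsilon_j\,\omega(s_{j+1})^2\le\omega(s_{j+1})^2
\int_{s_{j+1}}^{s_j}\omega(t)\frac{dt}{t}\le\Omega(s_j)-\Omega(s_{j+1}).
\]
Since $\varepsilon_j\ge\sqrt{\Omega(s_j)}$, it follows that
\[
\eta_{j+1}^2\le\frac{\eta_j^2}{4}+\omega(s_{j+1})^2\le\frac{\eta_j^2}{4}
+2\sqrt{\Omega(s_j)}-2\sqrt{\Omega(s_{j+1})}.
\]
Summing, we obtain
\begin{equation}\label{eq:cost}
\sum_{i\ge j}\eta_i^2\le\frac43\Bigl(\eta_j^2+2\sqrt{\Omega(s_j)}\Bigr)
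\le3\varepsilon_j .
\end{equation}
In particular $\eta_j\to0$, and hence $\varepsilon_j\to0$. All this is
true whatever the vectors $e_j$ are.

We now choose these vectors so that $p_j$ converges. Let $J_0=0$ and let
$J_{k+1}$ be the first index $j$ with
$\varepsilon_j\le\varepsilon_{J_k}/4$. For $J_k\le j<J_{k+1}$ put
$q_j=p_j-p_{J_k}$, and let $e_j$ be a unit vector with $q_j=|q_j|e_j$.
This rule only uses data which are known at step $j$. By Lemma
\ref{lem3}(a),
\begin{align*}
1+|p_{j+1}-p_{J_k}|^2&\le1+|q_j|^2+248\eta_j^2|q_j|+441\eta_j^2\\
&\le(1+565\eta_j^2)(1+|q_j|^2).
\end{align*}
Iterating and using \eqref{eq:cost}, we get, for $J_k\le j\le J_{k+1}$,
\[
|p_j-p_{J_k}|^2\le\exp(C\varepsilon_{J_k})-1\le C4^{-k}.
\]
Therefore $p_j$ converges to some $p\in\R^d$.

Finally, $x_j$ converges to a point $x\in B$, and $|x-x_j|\le s_j$ for
every $j$. For $s_{j+1}\le y\le s_j$ we thus have
$|\nabla F(x,y)-\nabla F(x_{j+1},y)|\le\omega(y)$. By \eqref{eq:phase},
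$\nabla F(x,y)\to(p,0)$ as $y\to0$. This contradicts the choice of $B$.
\end{proof}

\subsection{Orthogonal waves and the divergent case}

It is enough to construct the example for $d=2$, since one can add
variables on which $F$ does not depend. We need a simple estimate for
Poisson extensions.

\begin{lemma}\label{lem4}
Let $g\in C^3(\R^2)$ satisfy $|g|\le a\ell$ and $|D^kg|\le Ca\,r^{1-k}$
for $k=1,2,3$, where $a,\ell,r>0$. Then its Poisson extension $G$
satisfies
\[
|\nabla G(x,y)|\le\frac{Ca\ell}{y},\qquad
\|HG(x,y)\|\le Ca\min\Bigl\{\frac{\ell}{y^2},\frac1y,\frac1r\Bigr\}.
\]
\end{lemma}

\begin{proof}
The derivatives of order $k$ of the Poisson kernel have $L^1(dx)$ norm at
most $Cy^{-k}$. This gives the two bounds containing $\ell$. Since
$\partial_y^2G=-\Delta_xG$, every entry of $HG$ is a combination of first
derivatives of the Poisson extensions of the functions $\partial_ig$.
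This gives the bound $Ca/y$. The tangential second derivatives and
$\partial_y^2G$ are bounded by $C\|D^2g\|_\infty\le Ca/r$. For the mixed
derivatives and $y<r$, integrate the identity
$\partial_y(\partial_y\partial_iG)=-\Delta_x\partial_iG$ from height $r$
down to $y$. This gives the bound $Ca/r+Cr\|D^3g\|_\infty\le Ca/r$.
\end{proof}

Let $T$ be the $2$-periodic function equal to $|t|-1/2$ on $[-1,1]$. For
$0<\delta\le e^{-5}$, let $T_\delta=T*\varphi_\delta$, where
$\varphi_\delta(t)=\delta^{-1}\varphi(t/\delta)$ and $\varphi$ is a fixed
smooth probability density supported in $[-1,1]$. Then $|T_\delta|\le1/2$
and $|T_\delta^{(k)}|\le C\delta^{1-k}$ for $k=1,2,3$. Moreover
$T_\delta'(t)=T'(t)=\pm1$ when $\dist(t,\mathbb Z)\ge2\delta$. At the
remaining points the normal derivative is large.

\begin{lemma}\label{lem5}
Let $U$ be the Poisson extension of $T_\delta$ to the half-plane. If
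$\dist(t,\mathbb Z)<2\delta$, then
$|\partial_yU(t,\delta)|\ge\frac2\pi\log(1/\delta)-C$.
\end{lemma}

\begin{proof}
We have $T(t)=-4\pi^{-2}\sum n^{-2}\cos\pi nt$, where the sum is over the
odd positive integers. So the normal derivative of the extension of $T$
is
\[
\frac2\pi\log\Bigl|\frac{1+\zeta}{1-\zeta}\Bigr|,\qquad\zeta=e^{\pi(it-y)} .
\]
If $y=\delta$ and $t$ is within $3\delta$ of an integer $n$, this equals
$(-1)^n\frac2\pi\log(1/\delta)+O(1)$. Now convolve with $\varphi_\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}, part (b)]
We may assume that $\omega\le1$. The construction consists of steps
$j=1,2,\dots$, grouped into consecutive finite rounds labeled
$m=5,6,\dots$

We first fix the scales. Put $r_0=1$ and $\omega_0=\omega(1)$. If step
$j$ belongs to round $m$, let $r_j$ be the largest $r<r_{j-1}$ such that
\[
\omega(r)\log(r_{j-1}/r)=2m .
\]
Such an $r$ exists, since otherwise $\omega(r)<2m/\log(r_{j-1}/r)$ for
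all $r<r_{j-1}$ and the integral of $\omega(y)^3/y$ would converge. Put
\[
\omega_j=\omega(r_j),\qquad\delta_j=e^{-m/\omega_j}\le e^{-5},\qquad
\ell_j=\delta_jr_{j-1},
\]
so that $r_j=\delta_j\ell_j$. Round $m$ ends as soon as the sum of
$\omega_j^2$ over its steps is at least $m^2$. To see that this happens,
note that the maximality of $r_j$ gives
\[
\int_{r_j}^{r_{j-1}}\omega(y)^3\frac{dy}{y}\le
\int_0^\infty\min\{\omega_{j-1},2m/u\}^3\,du=3m\,\omega_{j-1}^2 .
\]
A round without end would therefore make the integral converge.

Next we define the waves. Choose smooth $2$-periodic functions
$0\le\psi_j\le1$ which equal $1$ on $[\delta_j,1-\delta_j]$, vanish near
$[-1,0]$ and satisfy $|\psi_j^{(k)}|\le C\delta_j^{-k}$ for $k\le3$.
Consider a round consisting of the steps $i+1,\dots,n$. To finite words
$\alpha$ in the letters $+,-$ we attach vectors $v_\alpha\in\R^2$ and
functions $\chi_\alpha$ on $\R^2$, starting afresh in each round with
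$v_\emptyset=0$ and $\chi_\emptyset=1$. At step $j$, for each word
$\alpha$ of length $j-i-1$, choose a unit vector $\nu_\alpha$ orthogonal
to $v_\alpha$ and put
\[
t_\alpha(x)=\frac{\nu_\alpha\cdot x}{\ell_j},\qquad
v_{\alpha\pm}=v_\alpha\pm\omega_j\nu_\alpha,\qquad
\chi_{\alpha\pm}=\chi_\alpha\cdot\psi_j(\pm t_\alpha).
\]
Summing over these words, define
\[
g_j=\omega_j\ell_j\sum_\alpha\chi_\alpha\,T_{\delta_j}(t_\alpha).
\]
By orthogonality, every word $\alpha$ of length $n-i$ satisfies
\begin{equation}\label{eq:pyth}
|v_\alpha|^2=\sum_{j=i+1}^n\omega_j^2\ge m^2 .
\end{equation}

The functions $\chi_\alpha$ used at step $j$ have disjoint supports. By
Leibniz's rule they satisfy
\[
|D^k\chi_\alpha|\le C\Bigl(\sum_{l<j}r_l^{-1}\Bigr)^k\le C\ell_j^{-k},
\qquad k=1,2,3 .
\]
Hence $g_j$ satisfies the hypotheses of Lemma \ref{lem4} with
$a=\omega_j$, $\ell=\ell_j$ and $r=r_j$. Let $G_j$ be its Poisson
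extension and put $F=\sum_jG_j$. The series converges uniformly, so $F$
is the Poisson extension of a bounded continuous function.

We check the bound on the Hessian. Since
$\omega_je^{2m/\omega_j}\ge2m$ and $\omega_{j-1}\le1$, the quotient
$\omega_j/r_j$ at least doubles at each step. If $r_k\le y<r_{k-1}$,
Lemma \ref{lem4} gives
\[
y\|HF(x,y)\|\le Cy\sum_{j<k}\frac{\omega_j}{r_j}+C\omega_k
+C\omega_k\sum_{j>k}\frac{\ell_j}{r_k}
\le Cy\,\frac{\omega(r_{k-1})}{r_{k-1}}+C\omega(r_k),
\]
which is at most $C\omega(y)$. For $y\ge1$ we have
$y\|HF\|\le C\sum_j\omega_j\ell_j\le C\omega(y)$. So a constant multiple
of $F$ has an $\omega$-Bloch gradient.

It remains to show that $\nabla F$ is unbounded along every ray. We claim
that for $0\le k<l$,
\begin{equation}\label{eq:sep}
\nabla F(x,r_l)-\nabla F(x,r_k)=\sum_{j=k+1}^l\nabla G_j(x,r_l)+O(1),
\end{equation}
with an absolute bound for the error. Indeed, by Lemma \ref{lem4}, for
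$j\le k$ the gradient of $G_j$ changes by at most $Cr_k/r_j$ between the
two heights. Also $|\nabla G_j(x,r_k)|\le C\ell_j/r_k$ for $j>k$, and
$|\nabla G_j(x,r_l)|\le C\ell_j/r_l$ for $j>l$. All three bounds have
geometric sums, which proves the claim.

Fix $x\in\R^2$ and a round $m$, with steps $i+1,\dots,n$. We follow $x$
through the round, starting with the empty word. Suppose that at step $j$
we have a word $\alpha$ with $\chi_\alpha=1$ on $B(x,r_{j-1})$. On this
disc $g_j$ coincides with the wave
$w=\omega_j\ell_jT_{\delta_j}(t_\alpha)$. If
$\dist(t_\alpha(x),\mathbb Z)<2\delta_j$, we stop. Otherwise
$T_{\delta_j}'(t_\alpha(x))=\pm1$, and with the same sign
\[
\nabla g_j(x)=\pm\omega_j\nu_\alpha,\qquad
\chi_{\alpha\pm}=1\ \text{ on }B(x,r_j).
\]
We then continue with the word $\alpha\pm$.

Suppose that we never stop, and let $\alpha$ be the final word. Then
$\sum_{j=i+1}^n\nabla g_j(x)=v_\alpha$. By Lemma \ref{lem4},
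$|\nabla_xG_j(x,r_n)-\nabla g_j(x)|\le Cr_n/r_j$. So \eqref{eq:pyth} and
\eqref{eq:sep} give
\[
|\nabla_xF(x,r_n)-\nabla_xF(x,r_i)|\ge m-C .
\]

Suppose instead that we stop at step $j$, and let $W$ be the Poisson
extension of $w$. Lemma \ref{lem5} gives
\[
|\partial_yW(x,r_j)|\ge\frac2\pi\,\omega_j\log(1/\delta_j)-C=\frac{2m}\pi-C .
\]
The function $g_j-w$ is bounded by $\ell_j$ and vanishes on
$B(x,r_{j-1})$. The $y$-derivative of the Poisson kernel at $h$ is at
most $C|h|^{-3}$. Hence
$|\partial_y(G_j-W)(x,r_j)|\le C\ell_j/r_{j-1}\le C$, and \eqref{eq:sep}
gives
\[
|\partial_yF(x,r_j)-\partial_yF(x,r_{j-1})|\ge\frac{2m}\pi-C .
\]

In both cases $\nabla F(x,\cdot)$ oscillates by at least $m/2-C$ on
$[r_n,r_i]$. Letting $m\to\infty$, we conclude that
$x\notin\D(\nabla F)$.
\end{proof}

\section{Infinite limits}

The creases of the waves above had to be smoothed, and each of them
produced only a finite oscillation. With a constant gauge we can keep the
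creases sharp and leave them untouched at later steps. As before, we
construct the example for $d=2$.

We say that a function $g$ has a \emph{corner} at $x\in\R^2$ if
\[
g(x+h)=g(x)+\Gamma(h)+O(|h|^2)\qquad\text{as }h\to0,
\]
where $\Gamma$ is continuous, positively homogeneous of degree one, and
has nonzero mean over the unit circle.

Corners are generic in the following sense. Let $g$ be continuous and
affine on each triangle of a locally finite triangulation of an open set.
At a vertex, or at an interior point of an edge, the mean of $\Gamma$ is
a linear function of finitely many of the values of $g$ at the vertices.
It is the same at all interior points of an edge. None of these linear
functions is identically zero. For a vertex, raising the value at that
vertex lowers the mean. For an edge, the mean is proportional to the jump
of the normal derivative, which changes when we raise the value at an
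opposite vertex. Now choose the values at the vertices independently and
uniformly in arbitrary nondegenerate intervals. As there are countably
many conditions, almost surely $g$ has a corner at every point of every
edge.

The building block uses pyramids of the kind familiar from differential
inclusions (\cite{C}).

\begin{lemma}\label{lem6}
Let $V$ be an open triangle, $v\in\R^2$ and $0<\eta<1$. There are a
locally finite triangulation of $V$, by triangles of diameter at most
$\eta$, and a continuous function $g$ on $V$, affine on each triangle,
such that:
\begin{description}
\item[(a)] $|g(x)|\le\eta\dist(x,\partial V)^2$ for $x\in V$.
\item[(b)] On each triangle, $|\nabla g|\le1$ and
$|v+\nabla g|^2\ge|v|^2+1/10$.
\item[(c)] The function $g$ has a corner at every point of every edge.
\end{description}
\end{lemma}

\begin{proof}
Take orthonormal vectors $e,\nu$ with $v=|v|e$, and put
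\[
\xi_0=\frac e2,\qquad\xi_\pm=\pm\frac\nu2-\frac{e}{16(1+|v|)} .
\]
Each of these three vectors satisfies $|\xi|<1$ and
$|v+\xi|^2\ge|v|^2+1/8$. The origin is interior to their convex hull. So
$P(h)=\max\{\xi_0\cdot h,\xi_+\cdot h,\xi_-\cdot h\}$ satisfies
$c|h|\le P(h)\le|h|$ for some $c>0$.

Write $\rho(x)=\dist(x,\partial V)$. Placing a fine finite grid in each
Whitney square of $V$, we obtain a set $S\subset V$ without accumulation
points in $V$ such that
\[
\dist(x,S)\le\min\{\eta\rho(x)^2/2,\ c\rho(x)/4\},\qquad x\in V .
\]
Put $\tilde g(x)=\min_{a\in S}P(x-a)$. Then
$0\le\tilde g\le\eta\rho^2/2$, and only the points $a$ with
$|x-a|\le\rho(x)/4$ can give the minimum. On a compact subset of $V$ only
finitely many points of $S$ are therefore involved. So $\tilde g$ is
piecewise affine, and $V$ has a locally finite triangulation, by
triangles of diameter at most $\eta$, on each of which $\tilde g$ is
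affine with gradient $\xi_0$, $\xi_+$ or $\xi_-$.

On each of these compact triangles, $\tilde g$ satisfies (a) and (b) with
strict inequalities. Each vertex belongs to finitely many triangles.
Hence the values at the vertices can be varied in small intervals without
destroying (a) and (b), and a generic choice gives (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
We begin with (a). Tile the plane by equilateral triangles of side $1$.
Let $f_0=g_0$ be continuous and affine on each of them, with generic
values in $[0,1/2]$ at the vertices. Then $g_0$ is $1$-Lipschitz and has
a corner at every point of the union $E_0$ of the edges.

Suppose that we have a function $f_{j-1}$ and a closed set $E_{j-1}$
whose complement is a disjoint union of open triangles, on each of which
$f_{j-1}$ is affine. We call them the faces of generation $j-1$. On each
such face define $g_j$ by Lemma \ref{lem6}, with $v=\nabla f_{j-1}$ and
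$\eta=2^{-j}$. Put $g_j=0$ on $E_{j-1}$ and $f_j=f_{j-1}+g_j$. Let $E_j$
be the union of $E_{j-1}$ and all the new edges. Then $E_j$ is closed and
$g_j$ is $1$-Lipschitz on $\R^2$. The faces of generation $j$ have
diameter at most $2^{-j}$, and $|\nabla f_j|^2\ge j/10$ on them. The
sequence $f_j$ converges uniformly to a bounded continuous function $f$,
and
\begin{equation}\label{eq:tail}
|f-f_j|\le\dist(\cdot,E_j)^2\le\dist(\cdot,E_j).
\end{equation}

Given $x\in\R^2$ and $y>0$, let $j=j(x,y)$ be the least index such that
$E_j$ meets the closed disc $\overline B(x,y)$. If $j\ge1$, the disc lies
in a face of generation $j-1$, and we let $v(x,y)$ be the gradient of
$f_{j-1}$ on that face. If $j=0$, put $v(x,y)=0$. Since $g_j$ is
$1$-Lipschitz and $\dist(\cdot,E_j)\le2y$ on the disc, \eqref{eq:tail}
gives
\begin{equation}\label{eq:flat}
|f(x+h)-f(x)-v(x,y)\cdot h|\le5y,\qquad|h|\le y .
\end{equation}
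Taking $y=|h|$, we get $|f(x+h)+f(x-h)-2f(x)|\le10|h|$. So $f$ is in the
Zygmund class and its Poisson extension $F$ has a Bloch gradient. By
\eqref{eq:flat} and Lemma \ref{lem1}, $\nabla_xF(x,y)-v(x,y)$ is bounded.

If $x$ lies in none of the closed sets $E_j$, then $j(x,y)\to\infty$ as
$y\to0$. Hence $|v(x,y)|\to\infty$, and so $|\nabla_xF(x,y)|\to\infty$.

Otherwise, let $j$ be the least index with $x\in E_j$. Then $g_j$ has a
corner at $x$ and, if $j\ge1$, the function $f_{j-1}$ is affine near $x$.
By \eqref{eq:tail}, $f$ has a corner at $x$ too. Let $\gamma\ne0$ be the
mean of the corresponding function $\Gamma$. As $y\to0$,
\begin{align*}
\frac{F(x,y)-f(x)}{y}&=\frac1{2\pi}\int_{\R^2}
\frac{f(x+h)-f(x)}{(|h|^2+y^2)^{3/2}}\,dh\\
&=\gamma\int_0^1\frac{t^2\,dt}{(t^2+y^2)^{3/2}}+O(1)
=\gamma\log\frac1y+O(1).
\end{align*}
By Lemma \ref{lem1}, the left side differs from $\partial_yF(x,y)$ by a
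bounded quantity. So $|\partial_yF(x,y)|\to\infty$, and (a) is proved.

For (b), let $\nabla F$ be $\omega$-Bloch with $\omega(0+)=0$. Suppose
that $|\nabla F(x,y)|\to\infty$ for every $x$ in a ball $B$. Then Lemma
\ref{lem2}(c) applies at all contact points in $B$. We repeat the
construction of Section 2.2 with $\eta_j=2^{-j}\eta_0$, arbitrary vectors
$e_j$ and a different stopping rule. Namely, we take each $s_j$ so small
that condition (i) holds and $\sigma_j\partial_yF(x_j,s_j)\le-1$. For
$j\ge1$ we also take $s_j$ smaller than the radius supplied by Lemma
\ref{lem3}.

As before, $x_j$ converges to a point $x\in B$ with $|x-x_j|\le s_j$.
Since $|p_{j+1}-p_j|\le21\eta_j$, the slopes converge. By Lemma
\ref{lem3}(b) and \eqref{eq:osc}, so does $\nabla_xF(x,y)$ as $y\to0$.
Moreover $\sigma_j\partial_yF(x,s_j)\le-1+\omega(s_j)<0$. Hence
$\partial_yF(x,\cdot)$ vanishes between $s_{j+1}$ and $s_j$ for every
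$j$. Thus $\liminf_{y\to0}|\nabla F(x,y)|<\infty$, which contradicts the
choice of $B$.
\end{proof}

\end{document}
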